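# Critical Slowing Down in Spherical Spin-Glasses, with Proofs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The divergence of the equilibrium relaxation time $\tau$ is determined rigorously for every spherical spin-glass with finitely many interaction orders and a discontinuous dynamical transition. Only two behaviours occur. If all the plateaus of the correlation function are non-degenerate, then $\tau\sim{\rm const}\,(T-T_d)^{-\gamma}$, where $\gamma$ is a sum of one Mode Coupling exponent per plateau. Otherwise $\log\tau$ diverges as a power of $T-T_d$, with explicit exponent and prefactor. For the $p$-spin model this proves the critical decay, the two scaling laws and the divergence of $\tau$, previously obtained by formal matched expansions. We also bound the decay time from above and below by a static integral, uniformly over models of bounded degree. The method is an exact equation for time as a function of the correlation, which obeys a maximum principle.

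## 1. Introduction

This paper asks how fast the relaxation time of a mean-field spin-glass diverges at the dynamical transition. We consider equilibrium dynamics only, with the thermodynamic limit taken first. Aging, finite-size effects and temperatures below $T_d$ are not discussed.

Castellani and Cavagna [1] derive the equation for the correlation function of the $p$-spin spherical model (PSM), following [2, 3]. By approximating its memory term, they argue that a plateau forms and becomes infinitely long at $T_d$. What is known beyond this is of two kinds.

The rigorous results are qualitative. The equation has a unique solution, which is completely monotone and has a known long-time limit [4–7], and this solution describes the large-$N$ Langevin dynamics [8]. These results do not give the rate at which the plateau grows.

The quantitative results are formal. Mode Coupling Theory (MCT) predicts a decay $t^{-a}$ towards the plateau, a departure $-t^b$ from it, and a relaxation time $(T-T_d)^{-1/2a-1/2b}$ [9, 10]. The derivations assume a scaling form in each time window, check its consistency, and match the windows (see [11] for an account that spells out the assumptions, and [12] for a multiple-scale version). They do not show that the actual solution follows these forms. To our knowledge this has not been proved, even for $p=3$.

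We proceed in three stages.

* **Bounds** (Theorem 1). The logarithm of the decay time is bounded on both sides by an explicit static integral. This is not an asymptotic statement, and it is uniform over models of bounded degree.
* **Power laws** (Theorem 2). We prove the MCT laws, including the existence of the amplitudes and the existence and uniqueness of the scaling functions. Any number of plateaus is allowed, and their exponents add.
* **Flat plateaus** (Theorem 3). In all remaining discontinuous cases $\tau$ has an essential singularity, whose leading term we compute.

For one plateau the values of the exponents belong to [9, 10], and our contribution is the proof. Formal results on flat plateaus are credited in Section 5. We are not aware of earlier statements of the uniform bounds, of the addition rule, or of the resulting classification.

## 2. Basic concepts

We first fix the notation and state the published results that we use.

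### 2.1 The equation for the correlation

The spins lie on the sphere $|\mathbf s|^2=N$. The Hamiltonian is a centred Gaussian field with covariance $N\nu(\mathbf s\cdot\mathbf s'/N)$, where $\nu(x)=\sum_{p=2}^P c_px^p$ and the $c_p\ge0$ are not all zero. The PSM is $\nu=x^p/2$ with $p\ge3$. Measuring time in units of $1/T$, the equilibrium correlation obeys

$$\dot\phi(t)+\phi(t)+\int_0^t m(\phi(t-u))\,\dot\phi(u)\,du=0,\qquad \phi(0)=1,\qquad m=\nu'/T^2. \tag{1}$$

Dembo and Subag [8] prove that, above the static transition, the empirical correlation of the dynamics started from the Gibbs measure converges to $\phi$ on bounded time intervals. The limit is $N\to\infty$, followed by the hardening of a soft spherical constraint. This covers all $T\ge T_d$. Our theorems are statements about (1).

Define

$$T_d^2=\sup_{0<x<1}\frac{(1-x)\nu'(x)}{x},\qquad F=\frac{\nu'}{T_d^2},\qquad \varepsilon=1-\frac{T_d^2}{T^2},$$

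so that $m=(1-\varepsilon)F$. The central object is

$$U_\varepsilon(x)=x-(1-x)m(x)=(1-\varepsilon)U_0(x)+\varepsilon x .$$

By the definition of $T_d$ we have $U_0\ge0$ on $[0,1]$. The function $U_\varepsilon$ is static in nature: it is $-(1-x)$ times the derivative of $\nu/T^2+x+\log(1-x)$, the function that locates the static transition in [1].

We use two published facts.

1. Equation (1) has a unique solution, and it is completely monotone [5, 6]. In particular $\phi$ is convex and $-1\le\dot\phi<0$.
2. For $\varepsilon\ge 0$, $\phi(\infty)$ is the largest zero of $U_\varepsilon$ in $[0,1]$ ([5]; [7, Proposition 1.4]). Thus $\phi(\infty)=0$ when $\varepsilon>0$.

Subtracting two copies of (1) gives $|\dot\phi_\varepsilon-\dot\phi_0|(t)\le C\varepsilon+C\int_0^t|\dot\phi_\varepsilon-\dot\phi_0|$. By Gronwall's inequality, $\phi_\varepsilon\to\phi_0$ on bounded time intervals as $\varepsilon\to0$.

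The *relaxation time* is $\tau=\int_0^\infty\phi\,dt$. Unless stated otherwise $0<\varepsilon\le1/2$, and we often omit the subscript $\varepsilon$. The letters $c,C$ denote positive constants that do not depend on $\varepsilon$, and $\sim$ means that the ratio tends to one.

### 2.2 Plateaus

We call the transition *discontinuous* if $F'(0)<1$. The polynomial $U_0$ then has zeros $q_1>\dots>q_n$ in $(0,1)$, with $n\ge1$, which we call *plateaus*. Each has an even order $2k_i$.

At a plateau $q$ we have $F(q)=q/(1-q)$ and $F'(q)=(1-q)^{-2}$. For small $\xi$,

$$U_\varepsilon(q+\xi)=F'(q)\,(g\,\xi^{2k}+d^2)\,\big(1+O(|\xi|+\varepsilon)\big),\qquad d^2=q(1-q)^2\varepsilon, \tag{2}$$

where $g=(1-q)^2U_0^{(2k)}(q)/(2k)!>0$. We call the plateau *simple* if $k=1$ and *flat* if $k\ge2$. For a simple plateau

$$g=1-\lambda,\qquad \lambda=\tfrac12(1-q)^3F''(q)\in(0,1).$$

The PSM has one simple plateau, at $q_d=(p-2)/(p-1)$, with $\lambda=1/2$. Models with two plateaus are studied in [13].

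In fact every pattern $(k_1,\dots,k_n)$ occurs. Take

$$V(x)=\prod_i\Big(\frac{x-q_i}{1-q_i}\Big)^{2k_i},\qquad \nu'(x)=\frac{x\,(1-V(x))}{1-x}.$$

As all $q_i\to0$, the polynomial $\nu'$ tends to $x+x^2+\dots+x^{\deg V}$, so its coefficients are positive for small $q_i$. This model has $T_d=1$, $F'(0)<1$ and $U_0=xV$.

## 3. Bounds

The difficulty in (1) is that the memory term couples widely separated time scales. We deal with it by a change of variables. In Sections 3.1–3.3 the transition need not be discontinuous.

### 3.1 Time as a function of the correlation

Let $\theta(x)$ be the time at which $\phi=x$. This function is convex and decreasing, with $\theta(1)=0$ and $\theta(x)\ge1-x$. Moreover $\tau=\int_0^1\theta\,dx$.

Put $t=\theta(x)$ in (1) and write

$$m(\phi(t-u))=m(x)+\int_x^1m'(y)\,\mathbf 1\{\theta(y)>t-u\}\,dy .$$

The first term contributes $m(x)(x-1)$ to the memory integral. In the second we substitute $z=\phi(u)$. The result is the exact equation

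$$\boxed{\ \frac1{|\theta'(x)|}+\iint_{S_\theta(x)}m'(y)\,dy\,dz=U(x)\ } \tag{3}$$

where

$$S_\theta(x)=\{(y,z):\ y,z>x,\ \ \theta(y)+\theta(z)>\theta(x)\}.$$

Here $y,z$ range over the domain of $\theta$, and we use the same notation for other functions. We write $S_\theta(x,x')$ for the part of $S_\theta(x)$ with $y,z<x'$.

The left side of (3) is positive, so $U(\phi(t))>0$. This is the inequality from which $T_d$ is obtained in [1], now without approximation. More importantly, $S_\theta(x)$ depends only on the ratios $\theta(y)/\theta(x)$, and it grows when they grow. This is the maximum principle on which all our proofs rest.

The use of the correlation as a clock is familiar from the theory of aging [14]. An analogy between MCT and distributional equations was noted by Montanari and Semerjian [15].

### 3.2 How much does the remote past matter?

Fix $x_{\min}\in(0,1)$. The definition of $T_d$ gives $F(1/2)\le1\le F(1)$. Hence the coefficients of $F$ are bounded, and $c\le m'\le C$ on $[x_{\min},1]$. In this subsection and the next, constants depend only on $P$ and $x_{\min}$. Set

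$$Z(x)=1+\int_x^1\theta(y)\,dy,\qquad Y(x)=\theta(x)+\frac{Z(x)}{\sqrt{U(x)}} .$$

**Lemma 1.** *Let $x_{\min}\le x<x'\le1$. Then*

$$0\le U(x)-\iint_{S_\theta(x,x')}m'(y)\,dy\,dz\le C\sqrt{U(x)}\,\frac{Z(x')}{\theta(x)},$$

*where the upper bound requires $\theta(x)\ge2\theta(x')$.*

*Proof.* The lower bound follows from (3). Let $t=\theta(x)$. The square $(x,\phi(t/2))^2$ lies in $S_\theta(x)$, so $\phi(t/2)-x\le C\sqrt{U(x)}$. By convexity,

$$\phi(t-u)-x\le C\sqrt{U(x)}\;u/t\qquad(0\le u\le t/2).$$

Letting $u\to0$ bounds the first term of (3) by $C\sqrt{U(x)}/t$. For $y\ge x'$, the section of $S_\theta(x)$ at $y$ is the interval $(x,\phi(t-\theta(y)))$. Its length is at most $C\sqrt{U(x)}\,\theta(y)/t$. Integrate over $y\ge x'$, and treat $z\ge x'$ in the same way. ∎

**Lemma 2.** *For $x_{\min}\le x<x'\le1$,*

$$Y(x)\le C\,Y(x')\exp\Big(C\int_x^{x'}\frac{dy}{\sqrt{U(y)}}\Big).$$

*Proof.* On $[0,2]$ we have $U\ge0$ and $|U''|\le C$. Taylor's formula with increments $\pm x_{\min}\sqrt{U(x)}$ then gives $|U'|\le C\sqrt U$ on $[x_{\min},1]$. Thus $\sqrt U$ is Lipschitz there.

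Suppose first that $x'-x\le c\sqrt{U(x')}$, with $c$ small. Then $\sqrt U$ varies by at most a factor 2 on $[x,x']$, and the integral in Lemma 1 is at most $U(x)/2$. So either $\theta(x)<2\theta(x')$, or $\theta(x)\le CZ(x')/\sqrt{U(x)}$. Since $Z(x)\le Z(x')+(x'-x)\theta(x)$, in both cases $Y(x)\le CY(x')$.

Now iterate. Each full step contributes at least $c/2$ to $\int dy/\sqrt U$, which bounds the number of steps. ∎

### 3.3 The decay time from the statics

Lemma 2 with $x'=1$, where $Y=1$, is an upper bound on $\theta$.

For a lower bound, note that $\theta$ lies above its tangent at $x$, and that this tangent vanishes at a point of $(x,1]$. Hence $S_\theta(x)$ contains the triangle $y,z>x$, $(y-x)+(z-x)<\theta(x)/|\theta'(x)|$. As $m'$ is nondecreasing, (3) gives $U\ge m'\theta^2/(2\theta'^2)$. Integrating,

$$\log\frac{\theta(x)}{\theta(x')}\ge\frac1{\sqrt2}\int_x^{x'}\sqrt{\frac{m'}{U}}\,dy\qquad(0<x\le x'<1).$$

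Choose $c$ such that $U\ge1/2$ on $[1-c,1]$, take $x'=\max(x,1-c)$, and use $\theta(x')\ge1-x'$. We have proved our first result.

**Theorem 1.** *Let $0<x<1$ and $I(x)=\int_x^1\sqrt{m'/U}\,dy$. There is a constant $C$, depending only on $x$ and $P$, such that for every $\nu$ of degree at most $P$ and every $T_d<T\le\sqrt2\,T_d$,*

$$\frac{I(x)}{\sqrt2}-C\ \le\ \log\theta(x)\ \le\ C\,(1+I(x)).$$

Since $C$ does not depend on the couplings, the bounds hold along any path by which the transition is approached, even if the mixture changes along the way.

### 3.4 The final tail

From now on the transition is discontinuous, and constants may depend on $\nu$. To pass from $\theta(x)$ to $\tau$ we must control the last part of the decay.

**Lemma 3.** *There are $x_1,C>0$ such that $\tau<\infty$ and, for all $0<x\le x_1$,*

$$(1-Cx)\,\tau\le\int_0^1\min\{\theta(y),2\theta(x)\}\,dy\le\tau .$$

*Proof.* Let $\mathcal M(t)=m(\phi(t))$. Integrating (1) gives

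$$\int_0^t(\phi-\mathcal M)=1-\phi(t)-(\mathcal M*\phi)(t)\le1 .$$

Choose $x_1$ such that $F(x)\le(1-c)x$ on $[0,x_1]$. Then $\phi-\mathcal M\ge c\phi$ once $\phi\le x_1$, so $\tau<\infty$.

From $\mathcal M\le F(1)\phi$ we get $(\mathcal M*\phi)(t)\le2F(1)\,\tau\,\phi(t/2)$. Hence $\int_0^\infty(\phi-\mathcal M)=1$, and $\tau\ge1$. At $t=2\theta(x)$,

$$c\int_t^\infty\phi\le\phi(t)+(\mathcal M*\phi)(t)\le(1+2F(1))\,x\,\tau .$$

Finally, $\int_0^t\phi=\int_0^1\min\{\theta,t\}\,dy$. ∎

## 4. Power laws

A simple plateau contributes a multiple of $\log(1/\varepsilon)$ to $I$. If all plateaus are simple, Theorem 1 therefore places the decay time between two powers of $\varepsilon$. We now find the exact asymptotics.

### 4.1 Where the exponents come from

For $\alpha>-1/2$, $\alpha\neq0$, let $\mu(du)=|\alpha|u^{\alpha-1}du$ on $(0,1)$. For a function $f$ defined on a subinterval of $(0,1]$, put

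$$\mathcal A_\alpha(f)=(\mu\otimes\mu)\{(u,v):f(u)+f(v)>1\}.$$

For $f(u)=u$ on $(0,1]$,

$$\mathcal A_\alpha(f)=\int_0^1\alpha u^{\alpha-1}\big(1-(1-u)^\alpha\big)\,du=1-\Lambda(\alpha),\qquad \Lambda(\alpha)=\frac{\Gamma(1+\alpha)^2}{\Gamma(1+2\alpha)} .$$

This is a Beta integral for $\alpha>0$, and it extends to $\alpha<0$ by analyticity. By a change of variables, $f(u)=u^\kappa$ gives $1-\Lambda(\alpha/\kappa)$ for $\kappa$ near 1.

The digamma function is increasing, so $\Lambda$ rises from 0 to 1 on $(-1/2,0)$ and falls from 1 to 0 on $(0,\infty)$. Each $\lambda\in(0,1)$ thus determines unique $a\in(0,1/2)$ and $b>0$, and hence $\gamma$, by

$$\Lambda(-a)=\Lambda(b)=\lambda,\qquad \gamma=\frac1{2a}+\frac1{2b}. \tag{4}$$

These are the exponents of [10].

### 4.2 Why only power laws?

The next lemma replaces the scaling ansatz. It says that any monotone function which nearly satisfies the same relation as a power law is nearly a power law, with a well-defined amplitude.

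**Lemma 4.** *Fix $\alpha$ as above, $K\ge1$ and $0<\delta\le1/2$. Let $G$ be positive, continuous and nondecreasing on $[1,R]$. Define*

$$f_r(u)=\frac{G(ru)}{G(r)}\ \ \Big(\frac1r\le u\le1\Big),\qquad \rho(r)=\log\frac{G(r)}r,\qquad \Delta(r)=\mathcal A_\alpha(f_r)-1+\Lambda(\alpha).$$

*(i) If $\Delta(r)\le K\big(r^{-\delta}+(r/R)^\delta\big)$ on $[K,R/K]$, then $f_r(u)\le K'u$ for all $r$ and $u$.*

*(ii) If $|\Delta(r)|$ obeys the same bound, then for every $\eta>0$ there is $L$ such that $\rho$ varies by at most $\eta$ on $[L,R/L]$.*

*The constants $K'$ and $L$ do not depend on $G$ or $R$.*

*Proof.* We need two elementary estimates. For $H\ge1$ and $u_0\le1/(2H)$,

$$(\mu\otimes\mu)\{u<u_0,\ v>1-Hu\}\le CHu_0^{1+\alpha}\le CHu_0^\delta. \tag{5}$$

For $|h|\le1/4$, the region with $1/4\le u\le1/3$ between the lines $v=1-u$ and $v=1-e^hu$ has measure at least $c|h|$. We call this region the *strip*. In it $v>1/2$.

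*Step 1: lower bounds propagate.* Let $D$ and $M_0\ge\max(K,4)$ be constants to be chosen. Consider a window $[r_-,r_0]$ with $r_-\ge1$ and $r_0\ge M_0r_-$. Put

$$e(r)=(r/R)^\delta+(r_-/r)^\delta,\qquad \chi(r)=(r/R)^\delta-(r_-/r)^\delta,$$

$$\psi(r)=D\max\{\chi(r)-\chi(r_0/2),\,0\}.$$

The function $\psi$ is nondecreasing and $\psi(r_0)>0$. For $r_0\le r\le R/M_0$ and $u\le1/2$,

$$\psi(r)-\psi(ru)\ge h:=D(1-2^{-\delta})\,e(r).$$

Given $D$, we take $M_0$ so large that $h\le2DM_0^{-\delta}\le1/4$.

Let $\rho_-$ be the minimum of $\rho$ on the window. Suppose that $\rho+\psi$ takes the value $\rho_-$ in $[r_0,R/M_0]$, and let $r$ be the first point of that interval where it does. Then $\rho+\psi\ge\rho_-$ on $[r_-,r]$, which means

$$f_r(u)\ge u\,e^{\psi(r)-\psi(ru)}\qquad(r_-/r\le u\le1).$$

So $f_r(u)\ge u$ on this range, and $f_r(u)\ge e^hu$ on $[1/4,1/3]$. Compared with $\{u+v>1\}$, the set defining $\mathcal A_\alpha(f_r)$ gains the strip and loses only points with $\min(u,v)<r_-/r$. By (5),

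$$\Delta(r)\ge ch-C(r_-/r)^\delta>Ke(r)$$

if $D$ is large. This contradicts the hypothesis. Hence $\rho\ge\rho_--\psi$ on $[r_0,R/M_0]$.

Since $G$ is nondecreasing, $\rho$ can drop by at most $\log M_0$ on any interval $[r,M_0r]$. Taking $r_0=M_0r_-$, we conclude that

$$\rho(r)\ge\rho(r_-)-2\log M_0-2D\qquad(1\le r_-\le r\le R).$$

This proves (i), and fixes $K'$.

*Step 2: upper bounds propagate.* Assume the hypothesis of (ii). We may enlarge $D$ and $M_0$, and we require $M_0\ge2K'$. Let $\rho_+$ be the maximum of $\rho$ on the window. Suppose that $r$ is the first point of $[r_0,R/M_0]$ where $\rho-\psi=\rho_+$.

Then $f_r(u)\le u$ on $[r_-/r,1]$, and $f_r(u)\le e^{-h}u$ on $[1/4,1/3]$. By (i), $f_r(u)\le K'u\le1/2$ for $u<r_-/r$. Compared with $\{u+v>1\}$, the set now loses the strip. It gains only points with $u<r_-/r$ and $v>1-K'u$, and their mirror images. Hence

$$\Delta(r)\le-ch+CK'(r_-/r)^\delta<-Ke(r)$$

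for large $D$, again a contradiction. Together with Step 1, this gives for $r_0\le r\le R/M_0$

$$\rho_--\psi(r)\le\rho(r)\le\rho_++\psi(r),\qquad \psi(r)\le D\big[(2r_-/r_0)^\delta+(r/R)^\delta\big]. \tag{6}$$

*Step 3: there is a window on which $\rho$ is almost constant.* Fix $\eta\in(0,1)$ and $M\ge M_0$. We will choose $\kappa>0$ small and then $L_1$ large. Assume $R\ge L_1^2$, and let $r_*$ maximize $\rho(r)+\kappa\log r$ on $[1,L_1]$. By (i),

$$\kappa\log(L_1/r_*)\le\rho(r_*)-\rho(L_1)\le\log K'.$$

So $r_*$ is large when $L_1$ is, while $r_*/R\le1/L_1$. In particular $r_*\ge M$, and $|\Delta(r_*)|$ is as small as we wish.

By maximality, $f:=f_{r_*}$ satisfies $f(u)\le u^{1-\kappa}$. If $\kappa\log M\le\eta$, this gives $f(u)\le e^\eta u$ on $[1/M,1]$.

Suppose that $f(u_0)<e^{-\eta}u_0$ for some $u_0\in[1/M,1]$. With $\omega=e^{-\eta/3}$, consider the rectangle

$$\omega u_0<u<u_0,\qquad 1-\omega u_0<v<1-\omega^2u_0 .$$

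Its measure is at least some $c_1(\eta,M)>0$. On it $u+v>1$, and therefore $u^{1-\kappa}+v^{1-\kappa}>1$. On the other hand $f$ is nondecreasing, so on the rectangle

$$f(u)+f(v)\le1-\frac{\omega^2-\omega^3}{M}+\sup_{0<v<1}(v^{1-\kappa}-v)<1$$

for small $\kappa$. It follows that

$$\Delta(r_*)\le\Lambda(\alpha)-\Lambda\big(\alpha/(1-\kappa)\big)-c_1\le-c_1/2$$

for small $\kappa$. This is impossible for large $L_1$. Hence $|\rho-\rho(r_*)|\le\eta$ on $[r_*/M,r_*]$.

Apply (6) to this window. For $L\ge\max(L_1,M_0)$, either $[L,R/L]$ is empty, or $R\ge L_1^2$ and on that interval

$$|\rho-\rho(r_*)|\le\eta+D\big[(2/M)^\delta+L^{-\delta}\big].$$

The right side is made arbitrarily small by choosing $\eta$, then $M$, then $L$. ∎

### 4.3 Uniqueness of the scaling functions

The same maximum principle identifies the limits that we shall obtain by compactness.

**Lemma 5.** *Let $\Theta_1,\Theta_2$ be positive and continuous on an open interval. Suppose that at its right end, which may be infinite, both tend to 0 and their ratio tends to 1. If, for a positive weight $w$ and all $x$,*

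$$\iint_{S_{\Theta_1}(x)}w(y)\,dy\,dz=\iint_{S_{\Theta_2}(x)}w(y)\,dy\,dz<\infty,$$

*then $\Theta_1=\Theta_2$.*

*Proof.* Suppose that $\Theta_1/\Theta_2$ takes a value $\kappa>1$, and let $x$ be the largest point where it does. The functions $f_i=\Theta_i/\Theta_i(x)$ satisfy $f_1<f_2$ to the right of $x$. Hence $S_{\Theta_1}(x)\subset S_{\Theta_2}(x)$.

At some $y>x$ we have $f_1(y)+f_2(y)=1$, so $f_1(y)<1/2<f_2(y)$. A neighbourhood of $(y,y)$ then lies in the second set and not in the first, and the two integrals differ. The case $\kappa<1$ is symmetric. ∎

We will pass to the limit in these integrals as follows. Suppose that convex nonincreasing functions converge pointwise to $\Theta$, with $\inf\Theta=0$. Then $\Theta$ is strictly decreasing where it is positive. If $\Theta(x)>0$, the set of $y,z>x$ with $\Theta(y)+\Theta(z)=\Theta(x)$ has zero area, because each $y$ allows at most one $z$. The indicators of the sets $S$ therefore converge almost everywhere, and so do their integrals over bounded regions.

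### 4.4 Approaching the plateau

We now follow the solution through a simple plateau $q$. We assume that the decay above it is understood:

> **(H)** There are scales $\sigma_\varepsilon\ge1$ such that $\theta_\varepsilon/\sigma_\varepsilon$ converges pointwise on $(q,1]$ to a finite function $\Theta$, which is positive on some interval $(q,q+\xi_0]$.

At the highest plateau $q_1$, (H) holds with $\sigma_\varepsilon=1$ and $\Theta=\theta_0$, by Section 2.1. We fix a small $\xi_0$, and take $\varepsilon$ small throughout.

Apply Lemma 4 with

$$\alpha=-a,\qquad \delta=a/2,\qquad G(r)=\theta_\varepsilon(q+\xi_0r^{-a}),\qquad R=(\xi_0/d)^{1/a}.$$

Write $\xi=\xi_0r^{-a}$ and $x=q+\xi$. Since $\xi\ge d$, we have $\varepsilon=O(\xi)$. The substitution $y=q+\xi u^{-a}$ shows that $S_\theta(x,q+\xi_0)$ has area $\xi^2\mathcal A_{-a}(f_r)$. By (2),

$$U(x)=F'(q)\,\xi^2\big[1-\lambda+O\big(r^{-a}+(r/R)^{2a}\big)\big].$$

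Above $q$ we have $m'\ge(1-\varepsilon)F'(q)$. The lower bound in Lemma 1 thus gives the hypothesis of Lemma 4(i). Therefore

$$\theta(q+\xi')\le C(\xi/\xi')^{1/a}\,\theta(q+\xi)\qquad(d\le\xi\le\xi'\le\xi_0).$$

Integrate over $\xi'$, using $1/a>1$ and $Z(q+\xi_0)\le1+\theta(q+\xi_0)\le C\theta(q+\xi_0)$. This gives

$$Z(q+\xi)\le C\,\xi\,\theta(q+\xi)\qquad(d\le\xi\le\xi_0). \tag{7}$$

For the opposite bound on $\Delta$, use Lemma 1 with $x'=q+\xi_0r^{-a/2}$. Here $\theta(x')\le Cr^{-1/2}\theta(x)$, so the lemma applies for large $r$. By (7), its error term is at most

$$C\xi^2r^{-(1-a)/2}\le C\xi^2r^{-a/2}.$$

On $(x,x')$ we have $m'\le F'(q)(1+Cr^{-a/2})$, and $S_\theta(x,x')\subset S_\theta(x,q+\xi_0)$. Hence $\Delta(r)\ge-C\big(r^{-a/2}+(r/R)^{2a}\big)$, and Lemma 4(ii) applies, uniformly in $\varepsilon$.

So for every $\eta$ there is $L$ such that $\log\big(\xi^{1/a}\theta_\varepsilon(q+\xi)\big)$ varies by at most $\eta$ on $Ld\le\xi\le1/L$. Letting $\varepsilon\to0$ and using Cauchy's criterion, we find $A\in(0,\infty)$ with

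$$\Theta(q+\xi)\sim A\,\xi^{-1/a}\qquad(\xi\downarrow0). \tag{8}$$

Comparing with the point $\xi=1/L$, we also get

$$\theta_\varepsilon(q+\xi)\approx A\,\sigma_\varepsilon\,\xi^{-1/a}. \tag{9}$$

The sign $\approx$ has a precise meaning: for every $\eta>0$ there is $L$ such that the relative error is at most $\eta$, for all $Ld\le\xi\le1/L$ and all sufficiently small $\varepsilon$.

### 4.5 On the plateau

Set $t_\varepsilon=A\sigma_\varepsilon d^{-1/a}$ and $\Psi_\varepsilon(\xi)=\theta_\varepsilon(q+d\xi)/t_\varepsilon$. Near $q$ we have $U\ge cd^2$. By (7) and (9), $Y(q+Ld)\le Ct_\varepsilon$ for a fixed large $L$. Lemma 2 then gives

$$Y(q+d\xi)\le C_\xi\,t_\varepsilon\qquad\text{for every fixed }\xi\le L. \tag{10}$$

The $\Psi_\varepsilon$ are thus convex, decreasing and locally bounded. Every sequence $\varepsilon\to0$ has a subsequence along which they converge locally uniformly on $\mathbb R$. By (9), any limit satisfies $\Psi(\xi)\sim\xi^{-1/a}$ as $\xi\to+\infty$, and in particular it is positive.

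Apply Lemma 1 with $x=q+d\xi$ and $x'=q+dM$, for $M$ large. Divide by $F'(q)d^2$ and pass to the limit using (2) and (7):

$$0\le1+(1-\lambda)\xi^2-{\rm area}\,S_\Psi(\xi,M)\le C_\xi\,M\,\Psi(M).$$

The right side vanishes as $M\to\infty$. Hence

$${\rm area}\,S_\Psi(\xi)=1+(1-\lambda)\xi^2\quad(\xi\in\mathbb R),\qquad \Psi(\xi)\sim\xi^{-1/a}\quad(\xi\to+\infty). \tag{11}$$

By Lemma 5, this problem has only one positive continuous solution. We call it $\Psi_\lambda$, since it depends on $\lambda$ alone. The whole family $\Psi_\varepsilon$ converges to it. Equation (11) is the $\beta$-scaling equation of MCT [10, 11], written for the inverse function.

### 4.6 Leaving the plateau

We apply Lemma 4 a second time, with

$$\alpha=b,\qquad \delta=\min(b,1/2),\qquad G(r)=\theta_\varepsilon(q-d\,r^b),\qquad R=(\xi_0/d)^{1/b}.$$

Write $\xi=d\,r^b$ and $x=q-\xi$. The substitution $y=q-\xi u^b$ shows that $S_\theta(x,q-d)$ has area $\xi^2\mathcal A_b(f_r)$. On $(x,q)$ we have $m'=F'(q)\big(1+O((r/R)^b)\big)$, and by (2)

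$$U(x)=F'(q)\,\xi^2\big[1-\lambda+O\big(r^{-2b}+(r/R)^b\big)\big].$$

The lower bound in Lemma 1 again gives the hypothesis of (i). Hence $G(1)\le CG(r)/r$.

By (9) and (10), $Z(q-d)\le Cd\,t_\varepsilon\le Cd\,G(1)$. So for large $r$ the error in Lemma 1, with $x'=q-d$, is at most $C\xi d/r\le C\xi^2/r$. This gives the hypothesis of (ii).

Thus $\log\big(\xi^{-1/b}\theta_\varepsilon(q-\xi)\big)$ varies by at most $\eta$ on $Ld\le\xi\le1/L$, for a suitable $L$. Rescaling $\xi$ by $d$ and letting $\varepsilon\to0$, we find $B_\lambda\in(0,\infty)$ with

$$\Psi_\lambda(-\xi)\sim B_\lambda\,\xi^{1/b}\qquad(\xi\to+\infty). \tag{12}$$

Comparing with the point $\xi=Ld$, we get

$$\theta_\varepsilon(q-\xi)\approx\tilde\sigma_\varepsilon\,\xi^{1/b},\qquad \tilde\sigma_\varepsilon=B_\lambda\,t_\varepsilon\,d^{-1/b}=A\,B_\lambda\,\sigma_\varepsilon\,d^{-2\gamma}. \tag{13}$$

This is the von Schweidler law.

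### 4.7 The divergence of the relaxation time

Let $q'$ be the next plateau below $q$, or 0 if there is none. By (13), $Y(q-1/L)\le C\tilde\sigma_\varepsilon$ for a fixed large $L$. On compact subsets of $(q',q)$, $U_\varepsilon$ is bounded below. Lemma 2 therefore shows that $\theta_\varepsilon/\tilde\sigma_\varepsilon$ is locally bounded on $(q',1]$.

Let $\tilde\Theta$ be a subsequential limit. By (13) and monotonicity, it is positive below $q$ and vanishes on $[q,1]$. Since $\tilde\sigma_\varepsilon\to\infty$, the error in Lemma 1 with $x'=1$ tends to zero. We obtain

$$\iint_{S_{\tilde\Theta}(x)}F'(y)\,dy\,dz=U_0(x)\quad(q'<x<q),\qquad \tilde\Theta(q-\xi)\sim\xi^{1/b}\quad(\xi\downarrow0). \tag{14}$$

By Lemma 5 the solution is unique, so the whole family converges.

If $q'>0$, this convergence is exactly hypothesis (H) at $q'$, with scale $\tilde\sigma_\varepsilon$. When all plateaus are simple we can therefore cross them one after the other.

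After the last one, $\theta_\varepsilon/\tilde\sigma_\varepsilon\to\tilde\Theta$ on all of $(0,1]$. Fatou's lemma, Lemma 3 and bounded convergence give, for small $x$,

$$\int_0^1\tilde\Theta\le\liminf\frac\tau{\tilde\sigma_\varepsilon}\le\limsup\frac\tau{\tilde\sigma_\varepsilon}\le\frac1{1-Cx}\int_0^1\min\{\tilde\Theta(y),2\tilde\Theta(x)\}\,dy<\infty .$$

Letting $x\to0$ shows that $\tau/\tilde\sigma_\varepsilon\to\int_0^1\tilde\Theta$. We collect what has been proved.

**Theorem 2.** *Suppose that the transition is discontinuous and that all the plateaus $q_1>\dots>q_n$ are simple. Put $q_{n+1}=0$. Let $d_i,\lambda_i,a_i,b_i,\gamma_i$ be the quantities defined at $q_i$ in Section 2.2 and (4). Then (11), and (14) on each $(q_{i+1},q_i)$, have unique positive continuous solutions $\Psi_{\lambda_i}$ and $\Theta_i$. There are constants $A_i\in(0,\infty)$ such that, with $B_\lambda$ as in (12) and*

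$$\sigma^{(0)}=1,\qquad \sigma^{(i)}=\prod_{j\le i}A_jB_{\lambda_j}\big[q_j(1-q_j)^2\varepsilon\big]^{-\gamma_j},$$

*the following statements hold.*

*(a) At $T=T_d$, $\ \phi(t)-q_1\sim(A_1/t)^{a_1}$ as $t\to\infty$.*

*(b) As $T\downarrow T_d$, $\ \theta(q_i+d_i\xi)\sim A_i\,\sigma^{(i-1)}d_i^{-1/a_i}\,\Psi_{\lambda_i}(\xi)$ for each $\xi\in\mathbb R$.*

*(c) As $T\downarrow T_d$, $\ \theta(x)\sim\sigma^{(i)}\,\Theta_i(x)$ for each $x\in(q_{i+1},q_i)$.*

*(d) As $T\downarrow T_d$, with a finite positive constant,*

$$\tau\sim\sigma^{(n)}\int_0^{q_n}\Theta_n\,dx\sim{\rm const}\cdot(T-T_d)^{-(\gamma_1+\dots+\gamma_n)} .$$

Statements (b) and (c) are the two scaling laws of MCT. Statement (d) shows that each plateau multiplies the time already spent above it. This is why the exponents add, rather than the largest one dominating.

For the PSM, and for every $p\ge3$, we have $n=1$, $\lambda=1/2$ and $b=1$. Therefore

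$$\tau\sim{\rm const}\cdot(T-T_d)^{-\frac1{2a}-\frac12},\qquad \frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac12,$$

with the familiar values $a\simeq0.395$ and $\gamma\simeq1.765$.

The case $p=3$ provides a check. Here $F=4x^2$ and $q=1/2$. For $\Theta_1(x)=-\frac12\log2x$, the set $S_{\Theta_1}(x)$ is $\{y,z>x,\ yz<x/2\}$. The left side of (14) is then

$$\int_x^{1/2}8y\Big(\frac x{2y}-x\Big)dy=x(1-2x)^2=U_0(x).$$

By uniqueness this is the scaling function, so the final relaxation is exponential, as found in [9].

## 5. Flat plateaus

At a flat plateau $\lambda=1$, the exponents (4) vanish, and power laws no longer describe the decay. These are higher-order singularities of MCT. Their logarithmic decay laws, including the constant $\pi^2/6$ that appears below, were derived formally in [16, 17]. A time scale of Vogel–Fulcher type near such points is discussed in [18]. Here we prove that, at a flat plateau, both constants multiplying $I$ in Theorem 1 can be replaced asymptotically by $\pi/\sqrt6$.

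### 5.1 Crossing a flat plateau

Let $q$ have order $2k\ge4$, and put $x_0=q+\xi_0$. On $[q-\xi_0,x_0]$ define

$$\ell=\sqrt{U/m'},\qquad s(x)=\int_x^{x_0}\frac{dy}{\ell(y)} .$$

We have $|U'(q+\xi)|\le C|\xi|^{2k-1}+\varepsilon$. Together with (2), this gives $|\ell'|\le C(|\xi|^{k-1}+\sqrt\varepsilon)$. Given $\eta>0$, we can thus choose $\xi_0$ so that, for small $\varepsilon$ and all $x,y$ in the interval,

$$|d\log\ell/ds|=|\ell'|\le\eta,\qquad |m'(y)/m'(x)-1|\le\eta .$$

In the variables $u=s(x)-s(y)$ and $v=s(x)-s(z)$, the measure $m'(y)\,dy\,dz/U(x)$ then has a density between $(1-\eta)e^{-\eta(u+v)}$ and $(1+\eta)e^{\eta(u+v)}$.

The set $E_\kappa=\{u,v>0:\ e^{-\kappa u}+e^{-\kappa v}>1\}$ has area

$$\frac1{\kappa^2}\int_0^1\frac{-\log(1-w)}w\,dw=\frac{\pi^2}{6\kappa^2}.$$

Its two arms narrow exponentially at rate $\kappa$, so $e^{\eta(u+v)}$ is integrable on it for $\eta<\kappa$. Fix $0<\kappa_-<\pi/\sqrt6<\kappa_+$. We can choose $W$ large and $\eta<\kappa_+$ small so that

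$$(1-\eta)\iint_{E_{\kappa_-}\cap(0,W)^2}e^{-\eta(u+v)}>1,\qquad (1+\eta)\iint_{E_{\kappa_+}}e^{\eta(u+v)}<1. \tag{15}$$

We regard $\theta$ as a function of $s$, on any initial segment $[0,s_1]$ of its range. Constants may now depend on $\kappa_\pm$.

*Lower bound.* Suppose that the minimum of $\log\theta-\kappa_-s$ on the segment is attained at a point $x$ with $s(x)\ge W$. Then $\theta(y)/\theta(x)\ge e^{-\kappa_-u}$ for $u\le W$. By (15), the integral in (3) exceeds $U(x)$, which is impossible. So the minimum is attained at some $s<W$, and it is at least $\log\theta(x_0)-\kappa_-W$.

*Upper bound.* Let the maximum of $\log\theta-\kappa_+s$ on the segment be attained at $x$. Then $\theta(y)/\theta(x)\le e^{-\kappa_+u}$ for $x<y\le x_0$. Suppose that $e^{\kappa_+s(x)}\ge2$. Lemma 1, the second inequality in (15), and $Z(x_0)\le C\theta(x_0)$ give

$$c\,U(x)\le C\sqrt{U(x)}\;e^{-\kappa_+s(x)} .$$

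On the other hand $\sqrt{U(x)}\ge c\,\ell(x_0)e^{-\eta s(x)}$, and $\ell(x_0)$ is bounded below. Since $\eta<\kappa_+$, in all cases $s(x)\le C$. Lemma 2 then gives $\theta(x)\le C\theta(x_0)$. So the maximum is at most $\log\theta(x_0)+C$.

We have shown that, uniformly in small $\varepsilon$,

$$\kappa_-s(x)-C\le\log\frac{\theta(x)}{\theta(x_0)}\le\kappa_+s(x)+C\qquad(|x-q|\le\xi_0). \tag{16}$$

### 5.2 The essential singularity

Fix a small $x_*<q_n$. By Lemma 3, $x_*\theta(x_*)\le\tau\le4\theta(x_*)$.

Remove from $[x_*,1]$ the intervals $|x-q|<\xi_0$ around the flat plateaus. The remaining intervals contain only simple plateaus, so on them $\int dy/\sqrt U=O(\log\frac1\varepsilon)$, by (2). At their endpoints $Y$ is comparable to $\theta$, except at $x=1$, where $Y=1$. By Lemma 2, they contribute $O(\log\frac1\varepsilon)$ to $\log\theta(x_*)$. With (16), we obtain

$$\kappa_-I(x_*)-C\log\tfrac1\varepsilon\le\log\tau\le\kappa_+I(x_*)+C\log\tfrac1\varepsilon .$$

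By (2) and dominated convergence, the contribution of a flat plateau to $I(x_*)$ is asymptotic to

$$\int_{\mathbb R}\frac{d\xi}{\sqrt{g\,\xi^{2k}+d^2}}=\frac{\Gamma(\frac1{2k})\,\Gamma(\frac12-\frac1{2k})}{k\sqrt\pi}\;g^{-\frac1{2k}}\,d^{-\frac{k-1}k}.$$

This dominates $\log\frac1\varepsilon$, and the plateaus of highest order dominate the others. We can now let $\kappa_\pm\to\pi/\sqrt6$.

If the highest plateau is flat, we may also let $\varepsilon\to0$ in (16) at fixed $x>q_1$. At $\varepsilon=0$ we have $s(q_1+\xi)\sim\xi^{1-k_1}/\big((k_1-1)\sqrt{g_1}\big)$, which gives the decay at $T_d$. This completes the classification.

**Theorem 3.** *Suppose that the transition is discontinuous and that $k=\max_ik_i\ge2$. Then, as $T\downarrow T_d$,*

$$\log\tau\sim\frac{\sqrt\pi}{k\sqrt6}\,\Gamma\Big(\frac1{2k}\Big)\Gamma\Big(\frac12-\frac1{2k}\Big)\sum_{i:\,k_i=k}g_i^{-\frac1{2k}}\Big[q_i(1-q_i)^2\Big(1-\frac{T_d^2}{T^2}\Big)\Big]^{-\frac{k-1}{2k}} .$$

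*If $k_1\ge2$, then at $T=T_d$ and as $t\to\infty$,*

$$\phi(t)-q_1\sim\Big[\frac{\pi}{(k_1-1)\sqrt{6g_1}\,\log t}\Big]^{\frac1{k_1-1}} .$$

By Section 2.2, every $k\ge2$ is realized. For instance, a suitable mixture of 2-, 3-, 4- and 5-spin interactions has $\log\tau\sim{\rm const}\,(T-T_d)^{-1/4}$.

## 6. Conclusions

Once time is regarded as a function of the correlation, the memory term becomes a weighted area that depends monotonically on ratios of times. This property fixes the critical dynamics without any scaling assumption.

The divergence of $\tau$ can be read off from the zeros of the static function $U_0$. Each double zero multiplies $\tau$ by a power of $T-T_d$. For the $p$-spin model there is one such zero, and the predictions of MCT hold as theorems. A zero of order $2k\ge4$ makes $\log\tau$ diverge as $(T-T_d)^{-(k-1)/2k}$. This exponent is always below $1/2$, so no model in this class obeys the Vogel–Fulcher law $\log\tau\propto(T-T_d)^{-1}$.

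Some limits should be kept in mind. The amplitudes $A_i$ and $B_\lambda$ are shown to exist, but we have no closed form for them. Continuous transitions are covered only by Theorem 1, and the MCT equations with many wave-vectors are not treated. Finally, $N\to\infty$ is taken before $T\to T_d$, so the results say nothing about the activated processes that round off the transition in a finite system.
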